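\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\def\Z{{\bf Z}}\def\C{{\bf C}}\def\Q{{\bf Q}}\def\P{{\bf P}}
\newcommand{\cA}{\mathscr{A}}\newcommand{\cC}{\mathscr{C}}
\newcommand{\cE}{\mathscr{E}}\newcommand{\cF}{\mathscr{F}}
\newcommand{\cG}{\mathscr{G}}\newcommand{\cK}{\mathscr{K}}
\newcommand{\cM}{\mathscr{M}}\newcommand{\cO}{\mathscr{O}}
\newcommand{\cQ}{\mathscr{Q}}\newcommand{\cU}{\mathscr{U}}
\newcommand{\sY}{\mathsf{Y}}\newcommand{\sT}{\mathsf{T}}
\newcommand{\tY}{\widetilde{\mathsf{Y}}}
\newcommand{\bw}[1]{{\textstyle\bigwedge^{#1}}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Inf}{Inf}\DeclareMathOperator{\Forg}{Forg}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\ch}{ch}
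\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[The Torelli theorem for Gushel--Mukai threefolds]
{The theta divisor and the Torelli theorem\\ for Gushel--Mukai threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the theta divisor of the intermediate Jacobian of a Gushel--Mukai threefold in terms of stable objects in its Kuznetsov component. We show that it is singular along the sum of two double EPW surfaces and we compute its tangent cones there.

These results imply a Torelli theorem with no genericity assumption: two smooth Gushel--Mukai threefolds have isomorphic intermediate Jacobians if and only if they are period partners or duals, and this happens if and only if they are birational.
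\end{abstract}

\maketitle

\section{Introduction}

Torelli theorems are often proved by looking at the singularities of a theta divisor. For a general curve of large genus, the tangent cones at the double points are quadrics that cut out the canonical curve (\cite{AM}). A smooth cubic threefold is the projectivized tangent cone at the only singular point of its theta divisor (\cite{Be}).

The situation is more subtle for Gushel--Mukai (GM) threefolds, the smooth prime Fano threefolds of degree~10. Their intermediate Jacobians have dimension~10 and do not determine them. A GM threefold $X$ defines a six-dimensional vector space $V$ and a Lagrangian subspace $A\subset\bw3V$ with no decomposable vectors. Two GM threefolds are \emph{period partners} if they have the same Lagrangian, and \emph{duals} if their Lagrangians are $A$ and $A^\perp\subset\bw3V^\vee$. In both cases they are birational (\cite{DK1}).

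Debarre and Kuznetsov constructed in \cite{DK2} a canonical double cover $\tY^{\ge2}_A$ of the singular locus of the EPW sextic of $A$. They used it in \cite{DK3} to show that the period maps of GM threefolds and fivefolds factor through a morphism
\[
\wp\colon \mathbf M^{\rm EPW}/\text{duality}\longrightarrow \mathbf A_{10},
\]
where $\mathbf M^{\rm EPW}$ is the moduli space of Lagrangians with no decomposable vectors. Debarre, Iliev, and Manivel had computed the rank of the period map in \cite{DIM1}. Their conjecture on its general fiber says that $\wp$ is generically injective (see \cite{D,JLLZ}).

We prove that \emph{$\wp$ is injective}. More precisely, for any two smooth GM threefolds $X$ and $X'$, we have (Theorem~\ref{thm:torelli})
\[
J(X)\simeq J(X')\iff X,X'\text{ are period partners or duals}\iff X,X'\text{ are birational}.
\]
In particular, this classifies GM threefolds up to birational isomorphism. The conjecture of Debarre--Iliev--Manivel is the generic case of the first equivalence. The analogous statement with the Kuznetsov component in place of $J(X)$ was obtained in \cite{JLLZ} for general threefolds, and in \cite{BP}.

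The proof rests on two results about the theta divisor $\Theta$. The first is a parameterization. The numerical Grothendieck group of the Kuznetsov component is $\Z^2$. For objects $G$ and $G'$ of the orthogonal classes $(2,1)$ and $(-1,2)$, we express the theta function in terms of the determinant of $\RHom(G,G')$ (Theorem~\ref{thm:det}). We deduce that $\Theta$ is the Abel--Jacobi image of an eleven-dimensional moduli space of stable objects (Theorem~\ref{thm:param}). These objects are unobstructed, except over points of order~2. By the heat equation, the tangent cone at any other double point of $\Theta$ is therefore conormal to the period map.

The second result produces enough double points. We show that $\Theta$ is singular along the sum of two double EPW surfaces, and that its tangent cones there span the restrictions to $A$ of the Pl\"ucker quadrics of $\Gr(3,V)$ (Theorem~\ref{thm:sing}). Such a singular locus was predicted in \cite{DIM1}; we do not determine all the singularities of $\Theta$. The two results together show that this space of quadrics is intrinsic to $J(X)$, and it determines $A$ up to duality (Proposition~\ref{prop:recon}).

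The use of the heat equation goes back to Andreotti and Mayer. Theta divisors were related to moduli of sheaves or of stable objects in \cite{IM,BB} for cubic threefolds and in \cite{MT} for quartic double solids. Along the way, we see that $J(X)$ is never a product of Jacobians, so that every smooth GM threefold is irrational. For ordinary GM threefolds, irrationality was recently obtained from quantum cohomology in \cite{CC}.

We work over $\C$, and $\equiv$ denotes numerical equivalence. Isomorphisms of intermediate Jacobians respect the polarizations.

\section{Lagrangian subspaces and Pl\"ucker quadrics}

This section contains the projective geometry that we need. We fix a volume form on $V$. A \emph{Lagrangian} is always a Lagrangian subspace $A\subset\bw3V$ with no decomposable vectors.

\subsection{Reconstruction from quadrics}

For $v\in V$ and $\xi\in V^\vee$, set
\[
q_{v,\xi}(\omega):=\omega\wedge v\wedge\iota_\xi\omega .
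\]
These forms span the space $I_2\simeq\mathfrak{sl}(V)$ of quadrics containing $\Gr(3,V)$. We denote by $Q_A\subset\Sym^2A^\vee$ the space of their restrictions to $A$. It has no base points, and
\begin{equation}\label{eq:ker}
\Ker(q_{v,\xi}|_A)=\{\omega\in A\mid v\wedge\iota_\xi\omega\in A\}.
\end{equation}
The homogeneous coordinate ring $R$ of $\Gr(3,V)$ is Cohen--Macaulay of dimension~10, so the equations of $A$ form a regular sequence on $R$. In particular, $Q_A\simeq I_2$ has dimension~35.

Evaluation of quadrics is a quadratic map $\mu\colon\bw3V\to I_2^\vee\simeq\mathfrak{sl}(V)$. The endomorphism $\mu(\omega)$ has rank~1 exactly when $\omega$ is of the form $v\wedge\eta$ and is not decomposable, and its image is then $\C v$. Therefore, $\mu(A)$ determines the EPW sextic
\[
\sY_A=\{[v]\in\P(V)\mid K_v\ne0\},\qquad\text{where}\quad K_v:=A\cap(v\wedge\bw2V).
\]

\begin{proposition}\label{prop:recon}
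Let $A\subset\bw3V$ and $A'\subset\bw3V'$ be Lagrangians. If some linear isomorphism $A\simeq A'$ identifies $Q_A$ with $Q_{A'}$, then $(V',A')$ is isomorphic to $(V,A)$ or to $(V^\vee,A^\perp)$.
\end{proposition}

\begin{proof}
The bigraded algebra $\sT:=\Tor^{\Sym(\bw3V^\vee)}(R,\C)$ is unchanged by passing to the quotient by a regular sequence of linear forms. It can therefore be computed from $(A,Q_A)$. We obtain an isomorphism $\sT\simeq\sT'$ that extends the given isomorphism between $\sT_{1,2}=I_2$ and $\sT'_{1,2}=I'_2$.

Let $\Gamma$ be the neutral component of the automorphism group of $\sT$. We claim that its image in $\mathrm{GL}(I_2)$ is generated by $\mathrm{PGL}(V)$ and the scalars. If not, this image contains $\mathrm{SO}_{35}$ by Dynkin's classification (\cite{Dy}). Take a Levi subgroup of $\Gamma$ containing the image of $\mathrm{SL}(V)$. Up to isogeny, it has a simple factor $\Gamma_1$ that acts on $I_2$ through $\mathrm{SO}_{35}$ or $\mathrm{SL}_{35}$.

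The space $\sT_{2,3}$ of linear syzygies has dimension $35\cdot20-\dim I_3=700-560=140$. A nontrivial $\Gamma_1$-isotypic component of it would be the tensor product of a 35-dimensional representation with a space of dimension at most~4. The group $\mathrm{SL}(V)$ acts trivially on the second factor, so $-1\in\mathrm{SL}(V)$ would act trivially on this component. But it acts by $-1$ on $\sT_{2,3}$. Hence $\Gamma_1$ acts trivially on $\sT_{2,3}$, and the annihilator in $I_2$ of any element of $\sT_{2,3}$ is either $0$ or $I_2$.

On the other hand, a decomposition $V=\C v\oplus V_5$ makes the cone over $\Gr(2,V_5)$ a linear retract of the cone over $\Gr(3,V)$. Its Tor-algebra is thus a retract of $\sT$. In that algebra, multiplication is a perfect pairing between the five Pfaffians and their five syzygies, with values in a line. The annihilator of such a syzygy is neither $0$ nor $I_2$. This proves the claim.

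It follows that $I_2\simeq I'_2$ is a scalar multiple of a Lie algebra isomorphism. After replacing $(V',A')$ by its dual if necessary, we may assume $V'=V$ and $\mu(A')=\mu(A)$. Then $\sY_{A'}=\sY_A$, and this implies $A'=A$ by \cite[Proposition~B.8]{DK1}.
\end{proof}

\subsection{Double EPW surfaces}

Let $\sY^{\ge k}_A$ and $\sY^k_A$ be the loci where $\dim K_v\ge k$ and $\dim K_v=k$. We use the following facts from \cite[Theorems~5.1 and~5.2]{DK2}. The sextic $\sY_A$ is integral and normal. Its singular locus $\sY_A^{\ge2}$ is an integral normal surface of degree~40, and $\sY_A^{\ge3}$ is finite. Consider the exact sequence
\[
0\to\cF\to A^\vee\otimes\cO_{\P(V)}\to\cC\to0,\qquad \cF:=\bw2T_{\P(V)}(-3).
\]
There is a double cover $\tY_A\to\sY_A$ defined by $\cC(-3)$. On $\sY_A^2$, the spaces $K_v$ form a bundle $K=(\cC|_{\sY^2_A})^\vee$. The line bundle $\det(K^\vee)(-3)$ has order~2 and defines an integral double cover $\tY_A^{\ge2}\to\sY_A^{\ge2}$, whose only singularities are nodes over $\sY^3_A$. The canonical class of $\tY_A^{\ge2}$ is $3h$, where $h$ is the hyperplane class.

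By work of O'Grady (\cite{O1,O2,O3}), $\tY_A$ has a hyperk\"ahler resolution and is smooth for $A$ general, its covering involution is antisymplectic, and $\sY_{A^\perp}$ is the projective dual of $\sY_A$.

Let $\Omega\subset\P(A)$ be the irreducible fourfold swept out by the $\P(K_v)$, and let $\Pi\subset\Omega$ be the threefold swept out by those with $[v]\in\sY_A^{2}$. Write $\mu(\omega)=v\otimes\xi$ on $\Omega$. The hyperplane classes $h$, $h'$, $\zeta$ of $\P(V)$, $\P(V^\vee)$, $\P(A)$ then satisfy $2\zeta=h+h'$. For $A$ general, $\Omega$ is the blow-up of $\sY_A$ along $\sY^2_A$, with exceptional divisor $\Pi$, and $h'=5h-\Pi$. From $h^3\Pi=0$, $h^2\Pi^2=-80$, and duality, we get
\begin{equation}\label{eq:numbers}
(h^{4-j}h'^j)_{0\le j\le4}=(6,30,70,30,6),\qquad \zeta^4=\zeta^3h=42,\qquad\zeta^3\Pi=168 .
\end{equation}
These numbers are the same for all $A$, by specialization.

\begin{lemma}\label{lem:tangent}
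Let $A$ be any Lagrangian.
\begin{itemize}
\item[\rm(a)] The surface $\sY_A^2$ spans $\P(V)$, and the planes $K_v$, for $[v]\in\sY^2_A$, span $A$.
\item[\rm(b)] Over $\sY_A^2$, the tangent bundle of $\tY^{\ge2}_A$ is isomorphic to the pullback of $K$. Locally on the base, this also holds in any one-parameter family of Lagrangians whose general member has smooth $\tY_A$.
\end{itemize}
\end{lemma}

\begin{proof}
The fourfold $\Omega$ spans $\P(A)$, because $H^0(\cF)=0$ and $\cC$ is torsion-free on $\sY_A$. Since $168>42$, no member of $|h|$ or $|\zeta|$ contains $\Pi$. This proves~(a).

The fixed surface $\sY_A^2\subset\tY_A$ has conormal bundle $\cC(-3)|_{\sY_A^2}=K\otimes\det(K^\vee)(-3)$. This surface is Lagrangian, so its conormal bundle is also its tangent bundle. The second factor becomes trivial on $\tY_A^{\ge2}$. In a family, we scale the relative 2-form so that it is regular and nonzero on the smooth locus of the special fiber. It is then symplectic there.
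\end{proof}

\begin{lemma}\label{lem:quadric}
Assume that $\tY_A$ is smooth with Picard group $\Z h$. Let $\xi\in V^\vee$ define a reduced hyperplane section of $\sY_A^2$, and let $q\in\Sym^2A^\vee$ vanish on $K_v$ for all $v$ in this section. Then $q=q_{u,\xi}$ for some $u\in V$. If moreover $K_v\subset\Ker(q)$ for some $[v]\in\sY^2_A$ with $\xi(v)\ne0$, then $u\in\C v$.
\end{lemma}

\begin{proof}
The divisor $H\subset\Omega$ defined by $\xi$ is integral, and $q$ vanishes on the reduced divisor $H\cap\Pi$ of $H$. We have
\[
(2\zeta-\Pi)\cdot h\cdot h'^2=(2h'-4h)\cdot h\cdot h'^2<0,
\]
so $q$ vanishes on $H$. The quotient $q/\xi$ belongs to $H^0(\Omega,h')=V$. Therefore, $q-q_{u,\xi}$ vanishes on $\Omega$ for some $u$.

No quadric contains $\Omega$. Indeed, the complex $\bw2\cF\to\cF\otimes A^\vee\to\Sym^2A^\vee\otimes\cO$ is a resolution of $\Sym^2\cC$, by the acyclicity criterion. This sheaf thus has no associated points in codimension~3 or more, hence is torsion-free on $\sY_A$. Moreover, $\cF$ and $\bw2\cF$ are acyclic by Bott's theorem. Thus, $q=q_{u,\xi}$.

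For the last assertion, we may assume $\xi(v)=1$. Write $u=cv+u_0$ and $K_v=v\wedge K_0$, with $u_0\in\Ker\xi$ and $K_0\subset\bw2\Ker\xi$. By~\eqref{eq:ker}, $u_0\wedge K_0\subset A$. All nonzero elements of $K_0$ have rank~4. If $u_0\ne0$, the space $u_0\wedge K_0$ is therefore a pencil of 2-vectors of $\Ker\xi/\C u_0\simeq\C^4$. It contains a decomposable vector, which is absurd.
\end{proof}

\section{Moduli spaces of stable objects}

From now on, $X$ is a smooth ordinary GM threefold with Lagrangian $A$. We denote by $\cU$ and $\cQ$ the restrictions of the tautological bundles of $\Gr(2,V_5)$, and by $(J,\theta)$ the intermediate Jacobian.

\subsection{Known results}

The Kuznetsov component is $\cK:=\langle\cO_X,\cU^\vee\rangle^\perp$, and $\pr$ is the left adjoint of its inclusion. Its Serre functor is $\tau[2]$, where $\tau$ is an involution (\cite{KP}). Its numerical Grothendieck group is $\Lambda=\Z e_1\oplus\Z e_2$, and the Euler form is the opposite of the standard scalar product $\langle\ ,\ \rangle$. Here $e_1$ is the class of a rank-2 bundle with $c_1=-1$ and $c_2=5$, and $e_2$ is the class of the ideal sheaf of a conic. We identify $\Lambda$ with $\Z[i]$, so that $e_2=ie_1$.

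There is a $\tau$-invariant stability condition on $\cK$ with central charge the identity (\cite{PR,JLLZ}). We denote by $M(v)$ the moduli space of semistable objects of class $v$ and phase $\arg(v)/\pi\in[0,1]$. An object $E$ is \emph{fixed} if $\tau E\simeq E$. We use the following results.

\begin{itemize}
\item[(M1)] The spaces $M(v)$ are nonempty and form proper families as $X$ varies. At a stable object that is not fixed, such a family is smooth of relative dimension $v^2+1$ over the base (\cite{BL,PPZ2}).

\item[(M2)] The $\tau$-equivariant category is the K3 category of a GM fourfold, and it has a residual involution $\iota$. The biadjoint functors $\Inf$ and $\Forg$ preserve semistability, and $\Forg\circ\Inf=\mathrm{id}\oplus\tau$. Fixed stable objects are images under $\Forg$ of stable objects. The $\iota$-antiinvariant algebraic Mukai vectors form a negative definite lattice with no vector of square $-2$ (\cite{BP,PPZ2}, \cite[Theorem~8.1]{DIM2}).

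\item[(M3)] Assume that $X$ is very general. For $v$ primitive, $M(v)$ has no fixed objects and is smooth and projective. For $u\in\{e_1,e_2\}$, the moduli space $N_u$ of class $\Inf(u)$ is $\tY_B$, for some $B\in\{A,A^\perp\}$. Its Picard group is generated by $h$, the determinant line bundle of $\Inf(iu)$. The map $\Inf\colon M(u)\to N_u$ is the double cover $\tY^{\ge2}_B\to\sY^{\ge2}_B$ (\cite{PPZ1,PPZ2,JLLZ,FGLZ,DK3}). These surfaces have irregularity~10, and the Abel--Jacobi map of conics identifies the Albanese variety of $M(e_2)$ with $J$ (\cite{Lo,DK3}).

\item[(M4)] For every $X$, the functor $\pr[-1]$ identifies the moduli space of Gieseker stable sheaves of rank~2 with $(c_1,c_2,c_3)=(1,5,0)$ with $M(e_1)$. A general conic is smooth and its ideal sheaf is in $M(e_2)$. There is an object $b_X\in M(e_2)$ with a triangle $\cU[1]\to b_X\to\cQ^\vee$ (\cite{JLLZ}). The objects $G_x:=\pr(\cO_x)[-2]$, for $x\in X$, are stable and pairwise nonisomorphic (\cite[Theorem~1.1]{JLZ}; the projection used there differs from ours by duality, $\tau$, and a shift).
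\end{itemize}

For $X$ very general, the Hodge ring of $J$ is generated by $\theta$, because the monodromy of a Lefschetz pencil is Zariski dense in the symplectic group. In particular, $J$ is simple. We then freely use that $\dim(Z+Z')=\min(10,\dim Z+\dim Z')$ for irreducible subvarieties of $J$, and that Gauss maps of divisors are dominant (\cite[Chapter~8]{Dbook}).

The second Chern class defines an Abel--Jacobi homomorphism on numerically trivial classes in $K_0(\cK)$. The K3 category has no odd cohomology, so $\tau$ acts by $-1$ on $H^3(X)$. We can therefore extend this homomorphism to
\[
\AJ\colon K_0(\cK)\to J,\qquad\text{with}\quad\AJ(\tau E)=-\AJ(E).
\]
This can be done holomorphically in small families. Fixed objects are mapped to $J[2]$.

We let $u\in\{e_1,e_2\}$ and set $v_k:=ku+iu$. Note that $M(ie_2)=M(e_1)[1]$.

\begin{lemma}\label{lem:ext}
Let $a\in M(u)$.
\begin{itemize}
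\item[\rm(a)] A nonsplit extension of an object of $M(v_k)$ by $a$ is in $M(v_{k+1})$. The cone of a nonzero map from $a$ to an object of $M(v_{k+1})$ is in $M(v_k)$.
\item[\rm(b)] A nonzero map from an object of $M(2u)$ to an object of $M(v_2)$ either has image in $M(u)$ or has cone in $M(v_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
Work in the heart whose lowest phase is that of $u$, and call $\langle iu,\cdot\rangle$ the degree. Degrees are nonnegative, and the objects of degree~0 are the semistable objects of the lowest phase. An object of degree~1 is stable if and only if it has no nonzero quotient of degree~0. All the assertions follow.
\end{proof}

\subsection{Chern classes}

For a family $\cE$ of objects of class $v$ over a base $Z$, write $[\cE]=e_1\boxtimes\cE_1+e_2\boxtimes\cE_2+(\text{odd part})$ in rational topological K-theory. Set $c(\cE):=\sum_j c_1(\cE_j)e_j\in H^2(Z)\otimes\Lambda$. The class
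\[
\ell:=-\langle c(\cE),iv\rangle
\]
is unchanged if $\cE$ is twisted by a line bundle. It is the Bayer--Macr\`i class. It is positive on curves in $M(v)$, and it is ample if $X$ is very general and $v$ is primitive (\cite{BM,PPZ1}).

We also write $\theta$ for $\AJ^*\theta$. On a product, $P$ is the pullback of the Poincar\'e class, so that the sum and the difference of the two Abel--Jacobi maps pull $\theta$ back to $\theta_\pm:=\theta_1+\theta_2\pm P$. For a second family $\cE'$, of class $v'$, Grothendieck--Riemann--Roch gives
\begin{equation}\label{eq:grr}
c_1(\RHom(\cE,\cE'))=\langle c(\cE),v'\rangle-\langle v,c(\cE')\rangle+P .
\end{equation}
The last term comes from the intersection form on $H^3(X)$. Restricting to the diagonal gives $K_{M(v)}\equiv2\theta$; the sign in front of $P$ is thus confirmed by the ampleness of $K_{M(u)}$. If $v'=iv$, the complex $\RHom$ has rank~0 and amplitude $[0,1]$. Its determinant $\delta$ is a section of a line bundle of class $\ell_1+\ell_2-P$, and it vanishes exactly where $\Hom\ne0$.

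We set $S_u:=\AJ(M(u))$. This is a symmetric subvariety of $J$.

\begin{lemma}\label{lem:surfaces}
Assume that $X$ is very general.
\begin{itemize}
\item[\rm(a)] On $M(u)$, we have $\theta\equiv3\ell$, and $\AJ_*[M(u)]=2\theta^8/8!$.
\item[\rm(b)] The threefold $M(v_1)$ is irreducible. For general $z\in M(v_1)$, the intersection $(\AJ(z)+S_u)\cap S_{iu}$ is finite.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\RHom(\Inf a,\Inf b)=\RHom(a,b)\oplus\RHom(a,\tau b)$, hence $h\equiv2\ell$ on $M(u)$. Together with $2\theta\equiv3h$ and $h^2=80$, this gives $\theta\equiv3\ell$ and $\theta^2=180$, hence~(a).

Let $I\subset M(u)\times M(iu)$ be the locus where $\Ext^1(b,a)\ne0$. It is not the whole product, since $S_u+S_{iu}$ has dimension~4 and $M(v_1)$ has dimension~3. So it supports a divisor of class $\ell_1+\ell_2+P=\theta_+-\frac23(\theta_1+\theta_2)$, and it is connected because $\ell$ is ample. Computing Pontryagin products, we find that the sum map sends $\theta_+\cdot[M(u)\times M(iu)]$ to $168\,\theta^7/7!$, and each $\theta_j\cdot[M(u)\times M(iu)]$ to $108\,\theta^7/7!$. It thus sends our divisor to $24\,\theta^7/7!\ne0$.

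Hence, the extensions parameterized by $I$ fill a component of $M(v_1)$ whose image in $J$ has dimension~3. The sum map on $S_u\times S_{iu}$ is generically finite, so its infinite fibers lie over a set of dimension at most~2. For $z$ general in this component, the intersection in~(b) is therefore finite, and so is the nonempty set of $a$ with $\Hom(a,z)\ne0$. Thus, $c_2(-\RHom(\cA,z))>0$, where $\cA$ is the universal family on $M(u)$. This number depends only on the class of $z$, so every $z\in M(v_1)$ receives a nonzero map from some $a$. It follows that $M(v_1)$ is connected, hence irreducible.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $X$ be a special fiber of a one-parameter family with very general members. If $v^2\in\{1,5\}$, the limit in $M(v)$ of an irreducible component of the nearby moduli spaces is irreducible. In particular, the objects of $M(u)$ that are not fixed form an irreducible surface, on which $\AJ$ is quasi-finite.
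\end{lemma}

\begin{proof}
Let $\Forg(F)$ be a fixed object of class $v$, and let $w$ be the Mukai vector of $F$. Then $(w+\iota w)^2=2v^2$, hence $4w^2=2v^2+(w-\iota w)^2$. By (M2), $w^2\le-2$ if $v^2=1$, and $w^2\le2$ if $v^2=5$. The objects $F$ depend on $w^2+2$ parameters, so the fixed objects have codimension at least~2. The limit is connected in codimension~1 by Grothendieck's connectedness theorem, and it is smooth away from the fixed objects. It is therefore irreducible.

Objects that are not fixed deform by (M1), so they lie in the limit of the nearby surfaces $M(u)$. On this limit, $\theta\equiv3\ell$ by the Hodge index theorem.
\end{proof}

\subsection{Special extensions}

We say that a nonsplit extension $a\to z\to b$, with $a\in M(u)$ and $b\in M(iu)$, is \emph{good} if $\RHom(a,b)=0$.

\begin{lemma}\label{lem:good}
Let $a\to z\to b$ be a good extension. Near the point $\tau a\in M(u)$, the complex $\RHom(z,\cA)$ is $\cO^2\to\cO$, in degrees $1$ and $2$, and its entries are local coordinates. No nonsplit extension $G$ of $z$ by $\tau a$ is fixed.
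\end{lemma}

\begin{proof}
By Serre duality, $\Ext^1(b,\tau a)=0$, whereas $\Ext^1(b,a)\ne0$. So $a$ is not fixed. We have $\RHom(a,z)\simeq\RHom(a,a)$. Dually, $\Ext^2(z,\tau a)=\C$ and the Yoneda pairing between $\Ext^1(\tau a,\tau a)$ and $\Ext^1(z,\tau a)$ is perfect. This proves the first assertion.

If $G$ is fixed, then $\Hom(a,G)\ne0$, so the class of $G$ vanishes in $\Ext^1(a,\tau a)$. It then comes from $\Ext^1(b,\tau a)=0$, which is absurd.
\end{proof}

The next lemma is what allows us to treat all Lagrangians.

\begin{lemma}\label{lem:explicit}
Let $A$ be any Lagrangian and let $X$ be general among the ordinary GM threefolds with Lagrangian $A$. There are good extensions $a\to z\to b$, for $u=e_1$, and $a'\to z'\to b'$, for $u=e_2$, with the following properties.
\begin{itemize}
\item[\rm(a)] Some $G_x$ is a nonsplit extension of $z$ by $\tau a$.
\item[\rm(b)] Every nonsplit extension $G'$ of $z'$ by $\tau a'$ vanishes on a dense open subset of $X$. In particular, $\RHom(G_x,G')=0$ for $x$ general.
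\end{itemize}
Moreover, $\AJ(z)$ and $\AJ(z')$ can be chosen outside any given finite set.
\end{lemma}

\begin{proof}
The threefold $X$ corresponds to a general point $[V_5]\in\sY^2_{A^\perp}$. Its linear span is defined by a pencil of skew forms on $V_5$, whose kernels form a conic in $\P(V_5)$. The curve $\sY_A^{\ge2}\cap\P(V_5)$ is not supported on this conic. Otherwise, we would get a two-dimensional family of irreducible curves on $\sY_A^{\ge2}$ with self-intersection $40/20^2<1$, although two of them pass through a general point.

For $[v]$ on this curve and off the conic, the scheme $L=\{U\in X\mid v\in U\}$ is a line (\cite[Proposition~4.5]{DK1}). We define $a_L$ and $z$ by the exact sequences
\[
0\to a_L\to v^\perp\otimes\cO_X\to\cU^\vee\to\cO_L\to0,\qquad 0\to z\to\cQ^\vee\to\cO_L(-1)\to0 .
\]
Both sheaves are in $\cK$, so $\pr(\cO_L)=a_L[2]$ and $\pr(\cO_L(-1))=z[1]$. The sheaf $a_L$ is a slope-stable bundle. By (M4), applied to $\Ker(\cU^\vee\to\cO_L)$, it is in $M(e_1)$ and it moves with $L$.

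For $x\in L$, we get an extension $a_L\to G_x\to z$. Hence $z$ is stable by Lemma~\ref{lem:ext}. Since the $G_x$ are distinct, $\dim\Ext^1(z,a_L)\ge2$. As $\chi(z,a_L)=-1$, Serre duality gives $\Hom(\tau a_L,z)\ne0$.

Set $b:=b_X$. For $F\in\cK$, we have $\RHom(F,b)=\RHom(F,\cQ^\vee)$ and $\RHom(b,F)=\RHom(\cU,F)[-1]$. In particular, there is a nonzero map $z\to b$, whose kernel $a$ is in $M(e_1)$. The complex $\RHom(\cU,a_L)$ is
\[
v^\perp\otimes V_5^\vee\to H^0(\cU^\vee\otimes\cU^\vee)\to H^0(\cU^\vee|_L),
\]
with terms of dimensions $20$, $23$, $3$. The second map is onto. The kernel of the first one consists of the forms in the pencil that kill $v$, so it is zero. Thus $\RHom(b,a_L)=0$, that is, $\RHom(\tau a_L,b)=0$. The nonzero map $\tau a_L\to z$ then factors through $a$, so $a\simeq\tau a_L$. This proves~(a). The point $\AJ(z)=\AJ(b)-\AJ(a_L)$ moves with $L$ by Lemma~\ref{lem:limit}.

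By duality, we also obtain $\Hom(a_L,b)\ne0$ and $\RHom(a_L,\tau b)=0$. Consider a component of the divisor $\{\Hom\ne0\}\subset M(e_1)\times M(e_2)$ through $(a_L,b)$. It dominates the irreducible surface of Lemma~\ref{lem:limit} in $M(e_2)$, because $(\tau a_L,b)$ is not on this divisor. A general point $(F,a')$ of this component therefore has the following properties: $F$ is a slope-stable bundle, $a'$ and $\tau a'$ are the ideal sheaves of smooth conics $c$ and $c'$, and $\RHom(F,\tau a')=0$. Let $z'$ be the cone of a nonzero map $f\colon F\to a'$ and set $b':=F[1]$. This is a good extension, and $\AJ(z')$ moves with $(F,a')$.

By slope stability, the cokernel $T$ of $f$ has dimension at most~1. Its support does not contain $c'$, since $\Hom(F,\tau a')=0$. Therefore, $\Ext^1(T,\tau a')=\Hom(T,\cO_{c'})=0$. A nonzero map $z'[-1]\to\tau a'$ is thus nonzero on the rank-1 sheaf $\Ker(f)$, hence is generically an isomorphism. This proves~(b).
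\end{proof}

\section{The theta divisor of a very general threefold}

In this section, $X$ is very general.

\subsection{An exceptional divisor}

Let $D\subset M(v_2)$ be the set of nonsplit extensions of objects of $M(v_1)$ by objects of $M(u)$. It is connected, and we let $M_u$ be the component of $M(v_2)$ that contains it. This is a $\tau$-invariant sixfold. Set $Z:=M_u\cap\AJ^{-1}(S_{iu})$.

For $z\in M(v_1)$ and $a\in M(u)$, the space $\Ext^1(z,a)$ has dimension~1 unless $\Hom(\tau a,z)\ne0$. In that case, the extensions lie in $Z$ by Lemma~\ref{lem:ext}. So $D\smallsetminus Z$ is irreducible of dimension~5, and we let $D^\circ$ be its closure.

For $z$ general, $\Ext^1(z,a)$ jumps at finitely many $a$, by Lemma~\ref{lem:surfaces}. The extensions define a morphism $\widetilde S_z\to M_u$ on a blow-up of $M(u)$. On $\widetilde S_z$, the line of extension classes is $\det\RHom(z,\cA)^{-1}(F)$, where $F$ is an exceptional divisor. Write $c(\cA)=xu+y\,iu$, so that $\ell=-y$ on $M(u)$. By~\eqref{eq:grr}, the family $\cG$ of extensions has
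\[
c(\cG)=c(\cA)+(-x-y-F)u=-(y+F)u+y\,iu .
\]
The pullback of the class $\ell$ of $M_u$ is therefore $-3y-F$. In other words,
\begin{equation}\label{eq:test}
\theta-\ell\equiv F\qquad\text{on }\widetilde S_z .
\end{equation}

\begin{proposition}\label{prop:E}
On $M_u$, we have $\theta\equiv\ell+E_u$, where $E_u$ is an effective $\Q$-divisor with $\AJ(E_u)=S_{iu}$. The map $\AJ$ is quasi-finite outside $E_u$. For $z$ general, the pullback of $E_u$ to $\widetilde S_z$ is $F$.
\end{proposition}

\begin{proof}
We compute the class of $D^\circ$ in two ways. Let $\cG$ be the universal family on $M_u$.

First, let $\cF$ be the (twisted) universal family on the fourfold $N_u$. The complex $\RHom(\Forg\cF,\cG)$ on $N_u\times M_u$ has amplitude $[0,1]$ and rank $-4$. The class $c_5$ of its opposite is supported on the locus where $\Hom\ne0$. The map $\AJ$ vanishes on the objects $\Forg\cF$, because $N_u$ is simply connected and contains $\Inf(a)$. By Lemma~\ref{lem:ext}(b), this locus projects into $D\cup Z$. Its fiber over a general $G\in D^\circ$ consists of the finitely many objects $\Inf(a)$ with $\Hom(a,G)\ne0$.

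Since $N_u$ has no odd cohomology, the push-forward of $c_5$ to $M_u$ is linear in $c(\cG)$. It is invariant under twisting, hence is a multiple of $\ell$. Thus,
\begin{equation}\label{eq:rel1}
mD^\circ+C\equiv\beta\ell,\qquad\text{with $m>0$ and $C$ supported on $Z$.}
\end{equation}

Second, consider $c_3(-\RHom(\cA,\cG))$ on $M(u)\times M_u$. Here the odd cohomology contributes. Twist $\cA$ by a $\Q$-line bundle so that $c(\cA)=-\ell\,iu$. Let $o_1$ and $o_3$ be the components of $\ch(\cA)$ in $H^3(X)\otimes H^1(M(u))$ and $H^3(X)\otimes H^3(M(u))$.

We claim that $o_3=0$. On $M(u)^2$, the class $-\RHom(\cA,\cA)$ has rank~1 and $c_1=-P$. It is a line bundle outside the diagonal $\Delta$ and the graph $\Delta_\tau$ of $\tau$. Along them, the complex is $\cO\to\cO^2$, respectively $\cO^2\to\cO$, with entries the local equations. So its $\ch_2$ is $P^2/2-[\Delta]-[\Delta_\tau]$. As $\tau$ acts by $-1$ on $H^1$ and $H^3$, this class has no component in $H^1\otimes H^3$. That component is the pairing of $o_1$ with $o_3$, and $o_1$ is an isomorphism. This proves the claim.

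In $c_3=2\ch_3-c_1\ch_2+c_1^3/6$, the odd classes now contribute to the push-forward only through the term $\ell P^2/2$, with $\ell$ taken on $M(u)$. Since $\AJ_*\ell=6\,\theta^9/9!$, this term pushes forward to $-6\theta$. As before, we obtain
\begin{equation}\label{eq:rel2}
m'D^\circ+C'\equiv-6\theta+\beta'\ell,\qquad\text{with $C'$ supported on $Z$.}
\end{equation}

Eliminating $D^\circ$ from \eqref{eq:rel1} and~\eqref{eq:rel2} gives $\theta\equiv\gamma\ell+E_u$, with $E_u$ supported on $Z$. By Lemma~\ref{lem:surfaces}(b), the pullback of $E_u$ to $\widetilde S_z$ is exceptional. Comparing with~\eqref{eq:test}, we see that $\gamma=1$ and that this pullback is $F$.

We have $\theta^3E_u\equiv0$, hence $\theta^6=\theta^3\ell^3>0$, and $\AJ$ is generically finite. The divisor $E_u$ is exceptional and $-E_u$ is relatively ample. By the negativity lemma, $E_u$ is effective and contains all contracted curves. Finally, any $b\in M(iu)$ occurs in a nonsplit extension $a\to z\to b$. The projective space $\P(\Ext^1(z,\tau a))$ has positive dimension, maps finitely to $M_u$, and is contracted to $\AJ(b)$. Thus $\AJ(E_u)=S_{iu}$.
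\end{proof}

\subsection{A determinantal formula}

We write $M$, $E$ for $M_{e_1}$, $E_{e_1}$, and $M'$, $E'$ for $M_{e_2}$, $E_{e_2}$. The classes $2e_1+e_2$ and $-e_1+2e_2$ of $M$ and $M'$ are orthogonal. Consider the surjective map
\[
d\colon M\times M'\to J,\qquad (G,G')\mapsto\AJ(G')-\AJ(G),
\]
and the divisor $\mathbf E:=E\times M'+M\times E'$. Note that $\dim d(\mathbf E)\le8$.

\begin{theorem}\label{thm:det}
There is a symmetric theta divisor $\Theta\subset J$ such that
\[
d^*\Theta=\Div(\delta)+\mathbf E .
\]
\end{theorem}

\begin{proof}
The section $\delta$ is nonzero by Lemma~\ref{lem:explicit}. By Proposition~\ref{prop:E}, the right side is an effective $\Q$-divisor numerically equivalent to $d^*\theta$.

Let $W$ be a prime divisor that maps onto a divisor $\Gamma\subset J$. We claim that $d$ is smooth at a general point of $W$. We may assume that $W$ dominates $M$. As $W\not\subset\mathbf E$, the general fibers of $W\to\Gamma$ are surfaces that map generically finitely to $M$. If $d$ is not smooth along $W$, the 1-form conormal to $\Gamma$ at a general point vanishes along such a surface in $M$. This 1-form is general, since the Gauss map of $\Gamma$ is dominant. But a general 1-form has only finitely many zeros on the open set where $\AJ$ is an immersion. This proves the claim.

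By purity, the Stein factorization of $d$ is \'etale over $J$. It is trivial, because $M'$ receives a blow-up of $M(e_2)$, whose Albanese variety is $J$. So $d$ has connected fibers.

An effective divisor that is numerically trivial on the fibers is then the pullback of a $\Q$-divisor $\Theta$, by the negativity lemma (\cite[Lemma~3.3]{Bi}). By the claim, $\Theta$ has integral coefficients. Its class is $\theta$, and it is symmetric because $\delta$ is invariant under $(\tau,\tau)$.
\end{proof}

\begin{proposition}\label{prop:param}
An irreducible component of $M(-3e_1+e_2)$ is mapped onto $\Theta$ by $\AJ$.
\end{proposition}

\begin{proof}
Let $W$ be a component of $\Div(\delta)$ that dominates $\Theta$. Let $(G,G')\in W$ be general, and let $C$ be the cone of a nonzero map $G\to G'$. Then $\AJ(C)$ is a general point of $\Theta$.

We first show that $C$ is stable. It is a nonsplit extension of $G[1]$ by $G'$, so its Harder--Narasimhan polygon lies in the parallelogram spanned by $(-2,-1)$ and $(-1,2)$. If $C$ is unstable, it has two factors, of classes $(-1,0)$ and $(-2,1)$, or $(-2,0)$ and $(-1,1)$. For each of these classes $v$, we have $\dim\AJ(M(v))\le v^2+1$; for $v=(-2,0)$, note that fixed objects map to $J[2]$ and that strictly semistable objects map to $S_{e_1}+S_{e_1}$. In both cases, $\AJ(C)$ lies in a set of dimension at most~8, which is absurd.

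We next show that $\RHom(G,\tau G')=0$. If not, both the sum and the difference map send $W$ into $\Theta$, so that $W\cdot\theta_\pm^{10}\cdot(\theta_1+\theta_2)=0$. Let $W_1\subset M$ and $W_2\subset M'$ be general slices of $W$. When we add these two equations, the odd powers of $P$ cancel, and so does the contribution of the component of $[W]$ in $H^1\otimes H^1$. We obtain
\[
(W_1\times M'+M\times W_2)\cdot\theta_-^{10}\cdot(\theta_1+\theta_2)=0 .
\]
Hence, all components of $W_1$ and $W_2$ are contracted by $\AJ$. This implies $W\subset\mathbf E$, which is absurd.

First-order deformations of the map $G'\to C$ with $C$ constant are classified by $\Ext^1(G',G)=\Ext^1(G,\tau G')^\vee=0$. So the cones $C$ depend on $\dim W=11$ parameters. They fill a dense subset of a component of the eleven-dimensional variety $M(-3e_1+e_2)$.
\end{proof}

\subsection{Singular points}

Set $T:=T_0J$. At a singular point of $\Theta$, the \emph{Hessian} is the quadratic term of a local equation. It is an element of $\Sym^2T^\vee$, possibly zero, defined up to a scalar.

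Write $M(e_1)=\tY^{\ge2}_B$ as in (M3), and let $v(a)\in\sY^2_B$ be the image of $a$. By Lemma~\ref{lem:tangent}, $B^\vee$ injects into the ten-dimensional space $H^0(M(e_1),\Omega^1)=T^\vee$. We thus identify $T$ with $B$, in such a way that the tangent plane at $a$ is $K_{v(a)}$.

\begin{proposition}\label{prop:hessian}
The divisor $\Theta$ is singular along $S_{e_1}+S_{e_2}$. There is a rational map $\xi\colon M(e_2)\dashrightarrow\P(V^\vee)$ such that the Hessian at $\AJ(a)+\AJ(b)$ is a multiple of $q_{v(a),\xi(b)}$.
\end{proposition}

\begin{proof}
For $b$ general, let $\Gamma_b\subset M(e_1)$ be the curve where $\Ext^1(b,\cdot)\ne0$. The divisor $\Gamma_b+\tau\Gamma_b$ is defined by the determinant of $\RHom(\Inf(\cdot),\Inf b)$. It is therefore the pullback of a hyperplane section $\xi(b)$ of $\sY^2_B$. By~\eqref{eq:grr}, the linear equivalence class of $\Gamma_b$ determines $b$ up to finitely many choices, so $\xi$ is generically finite.

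This hyperplane section is reduced. Indeed, a multiple component would be contained in all the hyperplanes of the tangent plane to $\xi(M(e_2))$, hence would be a plane curve. Its degree would be at most~5, since $\sY_B^2$ is the singular locus of a sextic. Its preimage in $M(e_1)$ would then generate a nonzero abelian subvariety of $J$ of dimension at most~6, which is absurd.

Theorem~\ref{thm:det} gives $d(M\times E')\subset\Theta$, hence $S_{e_1}+\AJ(M)\subset\Theta$. Set $x:=\AJ(a)+\AJ(b)$. For $a_1\in\Gamma_b$, there is an object of $M(e_1+e_2)$ with Abel--Jacobi image $\AJ(a_1)+\AJ(b)$. Therefore,
\[
x+\AJ(a_1)+\AJ(a_2)\in\Theta\qquad\text{for all }a_2\in M(e_1).
\]
For $a_2=\tau a_1$, this surface passes through $x$ with tangent plane $K_{v(a_1)}$. These planes span $T$, because the curve $\Gamma_b$ generates $J$. So $\Theta$ is singular at $x$, and its Hessian vanishes on all these planes. The kernel of the Hessian contains $K_{v(a)}$, which is tangent to the singular locus. We conclude by Lemma~\ref{lem:quadric}.
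\end{proof}

\section{Application to the Torelli problem}

We now specialize the results of the previous section to arbitrary Lagrangians.

\subsection{Tangent cones are conormal to the period map}

Let $X$ be any smooth ordinary GM threefold. The differential $H^1(X,T_X)\to\Sym^2T$ of the period map has rank~20 (\cite[Theorem~5.1]{DIM1}). We denote by $N_X\subset\Sym^2T^\vee$ the annihilator of its image. It has dimension~35.

\begin{theorem}\label{thm:param}
Over a small versal deformation space of $X$, there is an irreducible component $\cM$ of the relative moduli space $M(-3e_1+e_2)$ whose Abel--Jacobi image is a family of symmetric theta divisors.
\end{theorem}

\begin{proof}
There are finitely many components and finitely many families of symmetric theta divisors. Proposition~\ref{prop:param} applies at all very general points of the base, so one pair $(\cM,\Theta)$ occurs for a set of points that is not contained in a countable union of proper analytic subsets. Then $\AJ(\cM)\subset\Theta$ for dimension reasons, and equality holds by properness.
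\end{proof}

\begin{corollary}\label{cor:conormal}
The Hessians of a theta divisor of $J$ at all its singular points, with finitely many exceptions, belong to $N_X$.
\end{corollary}

\begin{proof}
Take $\Theta$ as in Theorem~\ref{thm:param}, and let $x\notin J[2]$ be a singular point. Then $x=\AJ(C)$ for some $C\in\cM$, and $C$ is not fixed. By (M1), $\cM$ is smooth over the base at $C$. Along any arc $X_t$ with $X_0=X$, we thus obtain a section $x_t\in\Theta_t$ through $x$.

Let $\Omega_t$ be the period matrix and let $\vartheta$ be the theta function of $\Theta$. We differentiate the identity $\vartheta(x_t,\Omega_t)=0$ at $t=0$. Since $x$ is singular, only the derivative with respect to $\Omega_t$ remains. By the heat equation, it is the pairing of $\dot\Omega_0$ with the Hessian at $x$.
\end{proof}

\subsection{The double points survive specialization}

\begin{theorem}\label{thm:sing}
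Let $A$ be any Lagrangian and let $X$ be general among the ordinary GM threefolds with Lagrangian $A$. There are an isomorphism $T\simeq B$, with $B\in\{A,A^\perp\}$, and an irreducible fourfold $\Sigma$ in the singular locus of $\Theta$, with the following property. The Hessians at the general points of $\Sigma$ have rank~$6$ and span $Q_B$. In particular, $N_X=Q_B$.
\end{theorem}

\begin{proof}
Choose a family over a curve with central fiber $X_0=X$ and with very general members. After a finite base change and shrinking, the varieties, divisors, and maps of Section~4 form families over the punctured curve, and $\Theta$ extends as a family of symmetric theta divisors. We denote limits by the subscript~$0$.

By Lemma~\ref{lem:limit}, $M_0$, $M'_0$, and the limits $S_0$ and $S'_0$ of $S_{e_1}$ and $S_{e_2}$ are irreducible. The classes of $S_0$ and $S'_0$ are multiples of $\theta^8$. So these surfaces generate $J$ and have finite stabilizers and generically finite Gauss maps. The fourfold $\Sigma:=S_0+S'_0$ is contained in the singular locus of $\Theta_0$ by Proposition~\ref{prop:hessian}.

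\emph{Step 1: the Hessian does not vanish identically on $\Sigma$.}
Take $z$ and $z'$ as in Lemma~\ref{lem:explicit}. We may assume that $\AJ(z)$ and $\AJ(z')$ are not in $J[2]$, that $\AJ(z)+S_0\ne S'_0$, and that $\AJ(z')+S_0'\ne S_0$. Then $z$ is not fixed, so it extends to a family $z_t$, which we choose general for $t\ne0$.

By Lemma~\ref{lem:good}, near $\tau a$, the extensions of $z_t$ are parameterized by the blow-up of a section in the smooth family $M(e_1)_t$. Along its exceptional divisor $F$, this blow-up maps to the locus where the family $M_t$ is smooth. By Proposition~\ref{prop:E}, the pullback of the closure of $E$ agrees with $F$ for $t\ne0$. It does not contain the central fiber, because $\AJ(E_0)\subset S'_0$. So it is equal to $F$. Therefore, every nonsplit extension of $z$ by $\tau a$ is a smooth point of $M_0$ at which $E_0$ has multiplicity~1. The same holds for the extensions $G'$ of $z'$ by $\tau a'$, with $M_0'$ and $E'_0$.

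One of the former extensions is some $G_x$. For $x$ general, $G_x$ is thus a smooth point of $M_0$ at which $E_0$ has multiplicity at most~1. Moreover, $\delta(G_x,G')\ne0$.

Now, $M_0\times M'_0$ is irreducible, $d$ is surjective on it, and $\delta$ does not vanish identically on it. Hence, the equality of Theorem~\ref{thm:det} extends to the smooth locus of the central fiber. It shows that $d^*\Theta_0$ has multiplicity at most~2 at $(G_x,G')$. The map $\AJ$ is constant on $X$, so $d(G_x,G')=\AJ(b')-\AJ(b)$ is in $\Sigma$. At this point, $\Theta_0$ has multiplicity~2.

\emph{Step 2: the identification of $T$.}
The surfaces $M(e_1)_t=\tY^{\ge2}_{B_t}$ extend to a family with central fiber $\tY^{\ge2}_B$, where $B\in\{A,A^\perp\}$. This fiber has only nodes, so the family has a simultaneous resolution after a base change. The map $\AJ$ extends to this resolution, and it maps the central fiber onto $S_0$.

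By Lemma~\ref{lem:tangent}(b), its differential is a map $K\to T_t\otimes\cO$, regular also at $t=0$. For $t\ne0$, it is the restriction of an isomorphism $g_t\colon B_t\to T_t$. The planes $K_v$ span $B$, so $g_t$ is regular at $t=0$. The image of $g_0$ contains all tangent planes to $S_0$, which generates $J$. So $g_0$ is an isomorphism.

\emph{Step 3: the span of the Hessians.}
The map $\xi$ of Proposition~\ref{prop:hessian} is defined at a general point $b$ of the central fiber. By Step~1 and continuity, the Hessian at a general point of $\Sigma$ is a nonzero multiple of $q_{v,\xi(b)}$, where $[v]$ is a general point of $\sY^2_B$.

These points $v$ span $V$. The tangent plane to $S'_0$ at $b$ therefore lies in the kernel of $q_{v,\xi(b)}$ for all $v\in V$. If $\omega$ is in this plane, \eqref{eq:ker} gives $V\wedge\iota_{\xi(b)}\omega\subset B$. As $\iota_{\xi(b)}\omega$ has rank at most~4 and $B$ has no decomposable vectors, we obtain $\iota_{\xi(b)}\omega=0$. The tangent plane is thus contained in $B\cap\bw3\Ker\xi(b)$, and $\xi(b)\in\sY^{\ge2}_{B^\perp}$. Since $S'_0$ generates $J$ and has a generically finite Gauss map, the points $\xi(b)$ are dense in this surface. They span $V^\vee$ by Lemma~\ref{lem:tangent}(a), so the Hessians span $Q_B$.

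When $\xi(v)\ne0$, the kernel of $q_{v,\xi}$ is $K_v\oplus(B\cap\bw3\Ker\xi)$ by~\eqref{eq:ker}. The general Hessian therefore has rank~6. Finally, $Q_B\subset N_X$ by Corollary~\ref{cor:conormal}, and both spaces have dimension~35.
\end{proof}

\subsection{The Torelli theorem}

\begin{theorem}\label{thm:torelli}
Let $X$ and $X'$ be smooth GM threefolds, ordinary or special. The following conditions are equivalent:
\begin{itemize}
\item[\rm(i)] $J(X)\simeq J(X')$ as principally polarized abelian varieties;
\item[\rm(ii)] $X$ and $X'$ are period partners or duals;
\item[\rm(iii)] $X$ and $X'$ are birational.
\end{itemize}
Moreover, $J(X)$ is indecomposable and is not the Jacobian of a curve.
\end{theorem}

\begin{proof}
By \cite{DK3}, the intermediate Jacobian depends only on the Lagrangian up to duality. To study it, we may therefore replace $X$ and $X'$ by general ordinary period partners.

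Assume (i) and identify the two theta divisors by a translation. Apply Theorem~\ref{thm:sing} to $X'$. It gives a fourfold of singular points whose general Hessians span $Q_{B'}$. Now apply Corollary~\ref{cor:conormal} to $X$. It shows that these Hessians lie in $N_X=Q_B$. Both spaces have dimension~35, so the isomorphism $B\simeq T\simeq B'$ identifies $Q_B$ with $Q_{B'}$. Proposition~\ref{prop:recon} gives~(ii).

The implication (ii)$\Rightarrow$(iii) is \cite[Corollary~4.16 and Theorem~4.20]{DK1}.

The Hessians of the theta divisor of a Jacobian have rank at most~4, so $J(X)$ is not a Jacobian. Suppose that $J(X)=J_1\times J_2$ is a nontrivial decomposition. The irreducible variety $\Sigma$ lies in $\Theta_1\times\Theta_2$, in $\mathrm{Sing}(\Theta_1)\times J_2$, or in $J_1\times\mathrm{Sing}(\Theta_2)$. In the first case, the Hessians along $\Sigma$ have rank at most~2. In the other cases, they have a common kernel, whereas $Q_B$ has no base points. So $J(X)$ is indecomposable. It is therefore equal to its Clemens--Griffiths component, which is a birational invariant (\cite{CG}). This proves (iii)$\Rightarrow$(i).
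\end{proof}

\begin{corollary}
The morphism $\wp$ is injective. In particular, two smooth GM fivefolds have isomorphic intermediate Jacobians if and only if they are period partners or duals.
\end{corollary}

\begin{proof}
Every Lagrangian is associated with a smooth GM threefold, and the period maps in dimensions 3 and~5 both factor through $\wp$ (\cite{DK3}).
\end{proof}

\end{document}
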